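\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\widetilde}
\newcommand{\om}{\omega}
\DeclareMathOperator{\hdim}{dim_H}
\DeclareMathOperator{\cost}{cost}

\title{The sharp bound for the dimension of Furstenberg sets in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 28A78, 28A80}
\keywords{Hausdorff dimension, Furstenberg sets, Kakeya sets, discretized sets}

\begin{document}

\begin{abstract}
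We prove that, for every $\alpha\in(0,1]$, a subset of $\R^3$ which meets a line in every direction in Hausdorff dimension at least $\alpha$ has Hausdorff dimension at least $1+2\alpha$. This is sharp, and settles the three-dimensional Furstenberg set conjecture. No regularity is assumed of the lines or of their intersections with the set. The only incidence theorems we use are the planar ones of Ren--Wang and Wang--Wu.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $\alpha\in(0,1]$. A set $E\subset\R^n$ is an \emph{$\alpha$-Furstenberg set} if each direction is the direction of some line $\ell$ with $\hdim(E\cap\ell)\ge\alpha$. Let $\gamma_n(\alpha)$ be the infimum of the Hausdorff dimensions of such sets. T.~Wolff \cite{Wolff} for $n=2$, and R.~Zhang \cite{Zhang1} in general, conjectured that
\begin{equation}\label{eq:conj}
\gamma_n(\alpha)=\frac{n-1}{2}+\frac{n+1}{2}\,\alpha .
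\end{equation}
The case $\alpha=1$ contains the Kakeya conjecture.

In the plane, the first improvements on the elementary bounds came from the work of N.~Katz and T.~Tao \cite{KT} and J.~Bourgain \cite{Bourgain}. They were extended to fractal families of lines by K.~H\'era, P.~Shmerkin and A.~Yavicoli \cite{HSY}. The planar problem was then solved by K.~Ren and H.~Wang \cite{RW}, building on the work of T.~Orponen and P.~Shmerkin \cite{OS}.

In $\R^3$, H.~Wang and J.~Zahl \cite{WZ} proved the Kakeya conjecture; see also \cite{GWZ}. For general $\alpha$, the best bound we can extract from the literature is
\[
\gamma_3(\alpha)\ge\max\Big\{1+\alpha,\ \frac{3+7\alpha}{4},\ 3\alpha\Big\}.
\]
The first term is elementary, the second follows from the two-ends hairbrush estimate of H.~Wang and S.~Wu \cite{WW1}, and the third from the Kakeya maximal estimate in \cite{OAI1}. All three are smaller than $1+2\alpha$ when $0<\alpha<1$. The conjectured exponents were obtained for exact incidences by Zhang \cite{Zhang2}, and for well-spaced tubes by L.~Guth, N.~Solomon and H.~Wang \cite{GSW}.

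Our main result is \eqref{eq:conj} for $n=3$ and all $\alpha$.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1]$ and $E\subset\R^3$. Suppose that for each $\om$ in a subset of $S^2$ of positive outer measure there is a line $\ell$ in direction $\om$ with $\hdim(E\cap\ell)\ge\alpha$. Then
\[
\hdim(E)\ge1+2\alpha .
\]
Moreover, $\gamma_3(\alpha)=1+2\alpha$.
\end{theorem}

The upper bound is a version of Wolff's example, recalled in the appendix. The lower bound follows from a discretized estimate, Theorem \ref{thm:disc}, in which separation of directions is replaced by the convex Wolff axiom. That estimate is the case $t=1$ of the three-dimensional Furstenberg conjecture in the introduction of \cite{WW1}. We do not obtain the other values of $t$ in that conjecture, nor \eqref{eq:conj} for $n\ge4$.

The Wang--Zahl theorem is a special case of Theorem \ref{thm:main} and is not used in the proof. We do borrow several ideas. Measuring the concentration of lines in planks is central to \cite{WZ,GWZ}, and following such a quantity through the scales is in the spirit of \cite{OAI2}. Our local densities are a form of the local entropy averages of \cite{HS}. Lemma \ref{lem:pinned} combines the bootstrapping for radial projections from \cite{OSW} with the linearization used for distance sets, as in \cite{KS}. What we add is a way to cross all scales with a controlled loss, however irregular the sets $E\cap\ell$ are. It is outlined in \S\ref{sec:strategy}.

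\section{Definitions and main tools}

\subsection{Notation}
We write $|\cdot|$ for cardinality or Lebesgue measure, $\mathcal N_\delta$ for the $\delta$-covering number, and $r_+=\max\{r,0\}$. A nonempty $\delta$-separated set $X$ is a \emph{$(\delta,s,C)$-set} if $|X\cap B(x,r)|\le Cr^s|X|$ for all $x$ and all $r\ge\delta$. Implicit constants may depend on $\alpha$.

\subsection{Coarse dimension}
To avoid repeated pigeonholing we use Hrushovski's coarse dimension; see \cite{Hr} and \cite[\S2.1]{BB}. We work in a sufficiently saturated nonstandard universe. Fix an infinite integer $\nu$ and an infinitesimal $\delta=\delta_\nu>0$, where $(\delta_n)$ is a standard sequence. Exponents, and parameters such as $r,w,\eta,\e$, are always standard.

A set is \emph{definable over} a finite tuple $\cB$ if it is the value at $(\nu,\cB)$ of the extension of a standard set-valued map. Put
\[
H(a|\cB)=\inf\Big\{\operatorname{st}\frac{\log|X|}{\log(1/\delta)}:\ a\in X,\ X\text{ definable over }\cB\Big\}.
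\]
We only consider tuples with $H(a)<\infty$. The function $H$ obeys the same rules as Shannon entropy:
\[
H(a,b|\cB)=H(a|\cB)+H(b|a,\cB),\qquad H(a|b,\cB)\le H(a|\cB).
\]
We write $I(a;b|\cB)=H(a|\cB)-H(a|b,\cB)$, and say that $\cB$ \emph{determines} $a$ if $H(a|\cB)=0$.

We write $a\equiv_{\cB}a'$ if $a$ and $a'$ lie in the same sets definable over $\cB$. In this case, for each $c$ there is $c'$ with $(a,c)\equiv_\cB(a',c')$. Every $a$ has an \emph{independent copy over} $\cB$. This is an $a'\equiv_\cB a$ with $I(a';c|\cB)=0$, where $c$ lists the objects introduced so far. Every nonempty definable set contains a \emph{generic} element, one for which that set attains the infimum above.

Let $\cO_r$ be the set of $\xi$ with $|\xi|\le\delta^{r-\e}$ for all $\e>0$. A \emph{unit} is an element of $\cO_0$ which lies in no $\cO_r$ with $r>0$. We denote by $[\xi]_r$ the dyadic cube of side comparable to $\delta^r$ containing $\xi$. The following observation will be used often:
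\begin{equation}\label{eq:copy}
H([\xi]_r|\cB)>0,\ \ \xi'\text{ an independent copy of $\xi$ over }\cB\quad\Longrightarrow\quad\xi-\xi'\notin\cO_r.
\end{equation}

\subsection{Main tools}
We use two planar theorems. In both, $\delta$ is small in terms of all other parameters.

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{thm:RW}
For $\sigma\in(0,1]$, $\tau\in(0,2]$ and $\e>0$ there is $\eta>0$ as follows. Let $\mathcal X$ be a $(\delta,\tau,\delta^{-\eta})$-set of dyadic $\delta$-squares. For each square, let a $(\delta,\sigma,\delta^{-\eta})$-set of about $N$ dyadic $\delta$-tubes meeting it be given. Then the total number of tubes is at least $N\delta^{\e-\min\{\tau,(\sigma+\tau)/2,1\}}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.1]{WW1}, \cite[Theorem 1.5]{WW2}}]\label{thm:WW}
Let $\e>0$ and $0<\e_2<\e_1<1$. Consider a $\delta$-separated family of lines, with $O(r/\delta)$ of them in each ball of radius $r\ge\delta$. For each line let $Y(\ell)$ be a union of $\delta$-balls along $\ell$ in the unit disc, with $|Y(\ell)|\ge\lambda\delta$. Suppose that every segment of length $\delta^{\e_1}$ carries at most a fraction $\delta^{\e_2}$ of $Y(\ell)$. Then $|\bigcup Y(\ell)|\ge\delta^{\e+\e_1/2}\lambda^{1/2}\sum|Y(\ell)|$.
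\end{theorem}

\begin{corollary}\label{cor:tools}
Let $X=(X_1,X_2)\in\cO_0^2$, $\zeta\in\cO_0$, $w>0$, and put $Y=([\zeta]_w,[X_1+\zeta X_2]_w)$.
\begin{enumerate}[(a)]
\item For $\sigma,\tau,\e$ as in Theorem \ref{thm:RW} there is $\eta>0$, independent of $w$, as follows. If $H([X]_r|\cB)\ge\tau r-\eta w$ and $H([\zeta]_r|\cB,[X]_w)\ge\sigma r-\eta w$ for $0\le r\le w$, then
\[
I([X]_w;Y|\cB)\ge\big(\min\{\tau,\tfrac{\sigma+\tau}2,1\}-\e\big)w.
\]
\item If $H([\zeta]_r|\cB,[X]_w)>0$ for all $r>0$, then for some $h\in[0,w]$,
\[
H([X]_w|\cB,Y)\le H([X]_w|\cB,[X]_h)+h-\tfrac12\big(w+H([\zeta]_w|\cB,[X]_w)\big).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $a=([X]_w,Y)$. Consider the finitely many functions of $a$ formed from $Y$, $[X]_r$ and $[\zeta]_r$, with $r$ in a fine finite grid. Intersect definable sets which nearly attain all their conditional dimensions over $\cB$. The resulting set contains $a$, so its cardinality is at least $\delta^{-H(a|\cB)+o(1)}$. Repeatedly discard the fibres which are much smaller than average. This gives a hyperfinite set on which all images and fibres have the cardinalities predicted by $H$, up to an arbitrarily small power of $\delta$.

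For (a), apply Theorem \ref{thm:RW} to this set, viewing $X$ as a point and $Y$ as a tube. For (b), view $X$ as a line and $Y$ as a point. Let $\kappa=\max_h\{H([X]_w|\cB,[X]_h)-(w-h)\}$. Keep each line with probability slightly below $\delta^\kappa$, and apply Theorem \ref{thm:WW} with $\e_1$ arbitrarily small.
\end{proof}

\section{Discretization and initial reductions}

\subsection{The discretized statement}
We identify $z=(v,g)\in\R^2\times\R^2$ with the line $\{(g+tv,t):t\in\R\}$.

\begin{theorem}\label{thm:disc}
Given $\alpha\in(0,1)$ and $\e>0$, there is $\eta>0$ such that the following holds for $\delta<\eta$ and $K\ge1$. Let $L\subset[-1,1]^4$ be nonempty and $\delta$-separated, and assume that
\begin{equation}\label{eq:wolff}
|L\cap(z+R\times R)|\le K|R|\,|L|
\end{equation}
for all $z$ and all rectangles $R\subset\R^2$ with side lengths in $[\delta,1]$. For $z\in L$ let $Y_z\subset[0,1]$ be a $(\delta,\alpha,\delta^{-\eta})$-set. Then
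\[
\mathcal N_\delta\{(g+tv,t):(v,g)\in L,\ t\in Y_{(v,g)}\}\ge K^{-1}\delta^{-1-2\alpha+\e}.
\]
\end{theorem}

\begin{lemma}
Theorem \ref{thm:disc} implies the lower bound in Theorem \ref{thm:main}.
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 3.3]{HSY}. Decrease $\alpha$ slightly. After countable pigeonholing and an affine map, there are $c>0$ and a set of $v\in[-1,1]^2$ of positive outer measure with the following property: for some $g(v)\in[-1,1]^2$, the set of heights $t\in[0,1]$ at which $(v,g(v))$ meets $E$ has $\mathcal H^\alpha_\infty$-content at least $c$.

Cover $E$ by small balls, and let $E_k$ be the union of those with radius in $(2^{-k-1},2^{-k}]$. For some large $k$, and for $v$ in a set of outer measure $\gtrsim k^{-2}$, the heights at which the line meets $E_k$ have content $\gtrsim k^{-2}$. Put $\delta=2^{-k}$. A maximal $\delta$-separated set of such $v$ gives a family $L$ satisfying \eqref{eq:wolff} with $K\lesssim k^2$. The discrete Frostman lemma \cite[Proposition A.1]{FO} provides the sets $Y_z$. Hence $E_k$ consists of at least $\delta^{-1-2\alpha+2\e}$ balls.
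\end{proof}

From now on we assume that Theorem \ref{thm:disc} fails for some $\alpha$ and $\e$. Take counterexamples with $\eta\to0$ and pass to the index $\nu$. Write $K=\delta^{-\beta+o(1)}$; note that $\beta\le3$. Choose $z$ generic in $L$, and then $t$ generic in $Y_z$ over $z$. Then
\begin{equation}\label{eq:frostman}
f(x):=H([t]_x|z)\ge\alpha x\qquad(0\le x\le1).
\end{equation}
We will reach a contradiction by proving that
\begin{equation}\label{eq:goal}
H([(g+tv,t)]_1)\ge1+2\alpha-\beta.
\end{equation}

\subsection{Cells}
A \emph{configuration} is a triple $(z,t,u)$ with $z$ generic in $L$ and $t,u\in\cO_0$. The number $t$ selects a point of the line, and $u$ selects a plane containing it. Until \S\ref{sec:end} the configuration is arbitrary, and \eqref{eq:frostman} is not assumed.

For $P=(x,y)\in[0,\infty)^2$ put $|P|=x+y$ and
\[
\om_P=([t]_x,[u]_y),\qquad F(P)=H(\om_P|z).
\]
We order points coordinatewise. The \emph{profile} $F$ is nondecreasing and $1$-Lipschitz in each variable. Its increments in one variable are nonincreasing in the other. We say that $P$ \emph{branches in $t$} if $F(x+r,y)>F(x,y)$ for all $r>0$, and similarly for $u$. Let
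\[
\varphi(y)=\sup\{x:F(x,y)=F(0,y)\},\qquad\psi(x)=\sup\{y:F(x,y)=F(x,0)\}.
\]
We call $P$ \emph{locked} if $F(x,y)=F(x,0)=F(0,y)$.

We identify $z$ with the bilinear polynomial $(g_2+Tv_2)+U(g_1+Tv_1)$, and expand it as
\[
z(T,U)=A(T-t)(U-u)+B(U-u)+C(T-t)+D.
\]
Given $P$ and a \emph{level} $b\in\R$, we always write $a=b+|P|$. The \emph{cell} of $z$ is
\[
Q(P,b)=\big(\om_P,[A]_b,[B]_{b+x},[C]_{b+y},[D]_{a}\big).
\]
In this definition only, the expansion is taken at the corner of the rectangle $\om_P$. Thus the cell records $\om_P$, and the restriction of $z$ to $\om_P$ up to an error $\delta^a$. When it is convenient to use $a$ as the variable we use square brackets: $Q[P,a]=Q(P,a-|P|)$, and likewise for other quantities.

To pass to the \emph{frame} of a cell, we subtract from $z$ the polynomial specified by the cell, divide by $\delta^a$, and rescale $\om_P$ to the unit square. Then $z,t,u$ have coordinates in $\cO_0$. We keep the same letters for the rescaled objects.

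The quantity to be estimated is
\[
\Psi(P,b)=H(z|Q(P,b))-H(z)+a+b-\beta.
\]
It is Lipschitz in $(P,b)$. The cell $Q((0,y),b)$ confines $z$ to a translate of $R\times R$, where $R$ is essentially a $\delta^b\times\delta^{b+y}$ rectangle. So \eqref{eq:wolff} gives
\begin{equation}\label{eq:base}
\Psi(P,b)\le x+2(a-1)_+.
\end{equation}
Apart from this inequality, the setting is symmetric in $t$ and $u$.

\subsection{Densities}
Fix $P$ and work in the frame of $Q=Q(P,b)$. Let $\theta$ be a tuple in $\cO_0$ which does not depend on $b$. Let $S=\ker\pi$ be a space of bilinear polynomials, where the entries of the matrix $\pi$ are polynomials in $\theta$ and some maximal minor is a unit. Put
\[
E_w(S;b)=H([z]_w\,|\,Q,[\theta]_w,[\pi z]_w).
\]

\begin{lemma}\label{lem:density}
For almost every $b$ the limit $e(S)=\lim_{w\to0}E_w(S;b)/w$ exists, and it does not change if $\theta$ is enlarged. For every $b$ and $w$ we have $E_w(S;b)\le\int_b^{b+w}e(S)$. Moreover, let $\theta_w$, $w=2^{-j}$, be tuples in $\cO_0$ of bounded length which do not depend on $b$. Then
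\begin{equation}\label{eq:indep}
I([z]_w;[\theta_w]_w|Q)=o(w)\quad\text{for almost every }b.
\end{equation}
\end{lemma}

\begin{proof}
By the chain rule, $E_w(S;b)$ is a subadditive function of the interval $[b,b+w]$, with values in $[0,4w]$. The supremum of its sums over partitions of an interval is additive, so it is the integral of a function $e(S)$. The difference between the two interval functions is nonnegative and superadditive, and has arbitrarily small sums over suitable partitions. By Vitali's covering theorem it is $o(w)$ almost everywhere.

The left side of \eqref{eq:indep} is $G(b)-G(b+w)$, where $G(b)=H([\theta_w]_w|Q(P,b))$ is monotone and $O(w)$. Its integral is therefore $O(w^2)$, and \eqref{eq:indep} follows from Borel--Cantelli. This also shows that enlarging $\theta$ has no effect.
\end{proof}

If $S\subset S'$ then $0\le e(S')-e(S)\le\dim S'-\dim S$. Submodularity of $H$ gives
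\begin{equation}\label{eq:super}
e(S)+e(S')\le e(S+S')+e(S\cap S'),
\end{equation}
provided that the sum and intersection are computed by dividing only by units. This will be so in every use below. Densities do not change when $\theta$ is replaced by a copy over $(z,\om_P)$.

Let $S_1$ be the span of $(T-t)(U-u)$. Let $S^t$ and $S^u$ consist of the polynomials vanishing on $T=t$ and on $U=u$, respectively. Let $S_3=S^t+S^u$, the space of polynomials vanishing at $(t,u)$. We write $M$ for the density of the whole space, and
\[
k=e(S_1),\qquad q=e(S^t)-k,\qquad p=e(S_3)-e(S^t),\qquad n=M-e(S_3).
\]
These four numbers lie in $[0,1]$ and are measurable functions of $(P,b)$. Note that $\partial_b\Psi=2-M$. We also put $k^-=M-e(\langle1,T,U\rangle)$ and $n^-=e(\langle1\rangle)$. By \eqref{eq:super}, $k\le k^-$ and $n^-\le n$.

If $P$ branches in $t$, then \eqref{eq:copy} and \eqref{eq:super}, applied to two independent copies of $t$, give the first of the inequalities
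\begin{equation}\label{eq:BL}
e(S^t)\le M/2,\qquad k\le M/3,\qquad e(S_3)\le(2M+1)/3.
\end{equation}
The other two hold if $P$ branches in both variables. To see this, take three independent copies $(t_i,u_i)$ over $(z,\om_P)$. All differences $t_i-t_j$ and $u_i-u_j$ are units. So the three lines $S_1$ are linearly independent with a unit minor, and so are the three evaluation functionals. Now apply \eqref{eq:super}.

\begin{lemma}\label{lem:planar}
Let $V_0\subset V_2$ depend on $\theta$, with $\dim V_2/V_0=2$. Let $V_1/V_0$ be the line $X_1+\zeta X_2=0$, in coordinates depending on $\theta$. Let $\sigma\in(0,1]$, and assume that along a sequence $w\to0$,
\[
H([\zeta]_r|z,\om_P,[\theta]_w)\ge\sigma r-o(w)\qquad(0\le r\le w).
\]
Put $e_i=e(V_i)-e(V_{i-1})$. Then, for almost every $b$, either $e_1=0$ or $e_2\ge\min\{1,e_1+\sigma\}$.
\end{lemma}

\begin{proof}
Write $V_2=\ker\pi$ and $V_0=\ker(\pi,X)$, and condition throughout on $Q,[\theta]_w$. The quantity $H([\pi z]_w|[\pi z]_r,[X]_r)$ lies between $H([\pi z]_w|[z]_r)$ and $H([\pi z]_w|[\pi z]_r)$. By Lemma \ref{lem:density}, at almost every $b$ both equal $(M-e(V_2))(w-r)+o(w)$. Hence
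\[
H([X]_r|[\pi z]_w)=(e_1+e_2)r+o(w).
\]
Corollary \ref{cor:tools}(a) now gives $e_2\ge\min\{e_1+e_2,(e_1+e_2+\sigma)/2,1\}$.
\end{proof}

\subsection{Comparing two cells}
Let $R=P+(m_1,m_2)$ with $m_i\ge0$. Put $m=m_1+m_2$ and $\mu=\min\{m_1,m_2\}$. Let $S_2=S^t$ if $m_1\ge m_2$, and $S_2=S^u$ otherwise. Split $[b,b+m]$ into three consecutive \emph{layers}, of lengths $\mu$, $m-2\mu$ and $\mu$. On the $i$-th layer let $J=e(S_i)-i/2$, with the densities taken at $P$.

\begin{lemma}\label{lem:step}
Let $a=b+|R|$ and $I=I(z;\om_R|Q[P,a])$. Then
\begin{gather}
\Psi(R,b)+I\le\Psi(P,b+m)+\int_b^{b+m}J,\label{eq:step}\\
\int_a^\infty(n[P,\cdot]-n[R,\cdot])_+\le I\le m,\label{eq:refund}
\end{gather}
and $k(R,\cdot)\le k(P,\cdot)$. If $\mu>0$, then \eqref{eq:refund} also holds with $n^-[R,\cdot]$ in place of $n[R,\cdot]$, and
\begin{equation}\label{eq:kernel}
H([v_1]_{b+w}|Q(R,b))\le\int_b^{b+w}k(P,\cdot)\qquad(0<w\le\mu).
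\end{equation}
In particular, $k^-(R,\cdot)\le k(P,\cdot)$ in this case.
\end{lemma}

\begin{proof}
The pair $(Q[P,a],\om_R)$ determines $Q[R,a]$. Therefore
\[
H(z|Q[R,a])+I=H(z|Q[P,a])+H(Q(P,b+m)|Q(R,b)).
\]
In the frame of $Q(P,b)$, the cell $Q(R,b)$ specifies $z$ up to errors in $A,B,C,D$ of sizes $1,\delta^{m_1},\delta^{m_2},\delta^m$. Expand the last term by the chain rule over short intervals of levels. An interval in the $i$-th layer contributes at most $E_w(S_i)$. This proves \eqref{eq:step}.

Let $\om^+=\om_{R+(w,w)}$ and $a'\ge a$. Up to $o(w)$, the number $w\,n[P,a']$ equals $H([D]_w|Q[P,a'],\om_{P+(w,w)})$. Adding $\om^+$ to the conditioning lowers this by at most $I(Q[P,a'+w];\om^+|Q[P,a'])$. The new conditioning determines the one in the corresponding expression for $n[R,a']$. If $w\le\mu$, it also determines $[A]_w,[B]_w,[C]_w$ in the frame of $Q[R,a']$, and hence the conditioning for $n^-[R,a']$. The losses, summed over a progression of values $a'\ge a$ with step $w$, telescope to at most $I+2w$. Fatou's lemma gives both versions of \eqref{eq:refund}.

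Finally, $E_w(S_1;b)$ is the dimension of $[v_1]_{b+w}$ given certain data. These data become coarser when $R$ is replaced by $P$. For $w\le\mu$, the data at $P$ are determined by $Q(R,b)$.
\end{proof}

\section{The proof of Theorem \ref{thm:disc}}

\subsection{Strategy}\label{sec:strategy}
Inequality \eqref{eq:goal} is an upper bound for $\Psi$ at $P=(1,0)$, while \eqref{eq:base} bounds $\Psi$ when $x=0$. We therefore want to decrease $P$, adjusting the level so that $\Psi$ increases by as much as $F$ decreases.

This is possible from a level which is \emph{marked}. Roughly, a level is marked if $k>0$ or $n<1$. The first property persists when $b$ is kept fixed. The second persists when $a$ is kept fixed, after a correction based on \eqref{eq:refund}. Where $F$ changes, the planar theorem shows that one of these two motions gains enough. Where $F$ is constant we use \eqref{eq:BL}. This loses something only when $x$ and $y$ must decrease together, and the total loss is at most $(1-\alpha)y/3$.

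To find a marked level, we look at a second line in the same cell. Either all such lines lie in a common plane, or the plane they span with $z$ varies. In the first case the problem is planar, and the resulting gain pays for the increase of $y$. In the second case the second line can replace a mark.

\subsection{Local inequalities}
A \emph{$t$-curve} is either a horizontal segment all of whose points branch in $u$, or a bounded piece of the graph of $\psi$, with its jumps filled in by vertical segments. We define $u$-curves symmetrically.

\begin{prop}\label{prop:local}
Let $y=\gamma(x)$ be a $t$-curve, and let $\sigma=\frac{d}{dx}F(x,\gamma(x))$. For almost every $x$ with $\sigma>0$, the following hold at $P=(x,\gamma(x))$ for almost every $b$.
\begin{enumerate}[(i)]
\item If $k>0$, then $p\ge\min\{1,k+\sigma\}$.
\item If $n<1$, then $q\le(n-\sigma)_+$.
\item If $k>0$ and $n<1$, then $n\ge k+\sigma$.
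\end{enumerate}
\end{prop}

The proof uses an estimate of pinned distance type.

\begin{lemma}\label{lem:pinned}
Let $X=(t,u)\in\cO_0^2$ and $\sigma>0$. Suppose that, over $\cB$ and as $r\to0$, we have $H([X]_r)=\tau r+o(r)$, $H([t]_r)=\sigma r+o(r)$ and $H([u]_r)>0$. Let $X'=(t',u')$ be an independent copy over $\cB$, and let $\zeta=(t'-t)(u'-u)$. Then, possibly after exchanging $X$ and $X'$, there is a sequence $w\to0$ along which
\[
H([\zeta]_r|\cB,X)\ge\sigma r-o(w)\qquad(0\le r\le w).
\]
\end{lemma}

\begin{proof}
We omit $\cB$. By \eqref{eq:copy}, both $t'-t$ and $\kappa=(u'-u)/(t'-t)$ are units. Let
\[
d=\liminf_{r\to0}r^{-1}\min\{H([\kappa]_r|X),H([\kappa]_r|X')\}.
\]
We may assume that $H([\kappa]_w|X)=dw+o(w)$ along a sequence $w\to0$. If $d=0$ we are done, because $\zeta=\kappa(t'-t)^2$.

Suppose that $d>0$. The line $Y=([\kappa]_w,[u'-\kappa t']_w)$ is determined by $X$ and $[\kappa]_w$, so $I([X']_w;Y)\le dw+o(w)$. By Corollary \ref{cor:tools}(a), $d\ge\min\{\tau,(\tau+d)/2,1\}$. Hence $d\ge\min\{\tau,1\}\ge\sigma$.

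Fix $N$, and let $h=w/N\le r\le w$. Let $Z$ be the rescaled position of $X'$ inside $[X']_r$. Given $X$ and $[X']_r$, the quantities $[\zeta]_{r+h}$ and $[\kappa Z_1+Z_2]_h$ determine each other. Corollary \ref{cor:tools}(a), applied over $[X']_r$, gives
\[
H([Z]_h\,|\,[X']_r,[\kappa]_h,[\kappa Z_1+Z_2]_h)\le(\tau-\sigma)h+o(w).
\]
On the other hand $H([Z]_h|X,[X']_r)=\tau h+o(w)$, and $(X,[X']_r)$ determines $[\kappa]_h$ and $[\zeta]_r$. Thus $H([\zeta]_{r+h}|X,[\zeta]_r)\ge\sigma h-o(w)$. Sum over $r=h,2h,\dots$, and let $N\to\infty$ slowly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Put $y=\gamma(x)$ and $\lambda=\gamma'(x)$. For both kinds of curve, $F(x+r,y)=F(P)+\sigma r+o(r)$ as $r\downarrow0$. Let $\sigma_1(x)$ be the supremum of $\partial_xF(x,y')$ over rational $y'>\gamma(x)$. At almost every $x$,
\begin{equation}\label{eq:trace}
F(x+r,y+w)-F(x,y+w)=\sigma_1r+o(w)\quad\text{if }0\le r=O(w),\ \lambda r\le w.
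\end{equation}
For the lower bound, compare with a fixed rational $y'>y$. For the upper bound, note that $\partial_xF(x',y+w)\le\sigma_1(x')$ when $\gamma(x')<y+w$, and take $x$ to be a Lebesgue point of $\sigma_1$.

\emph{The case $\lambda=0$.} The left side of \eqref{eq:trace} is at least $\sigma r-w-o(w)$. Taking $r/w$ large shows that $\sigma_1\ge\sigma$. So Lemma \ref{lem:planar} applies with $\theta=u$ and $\zeta=t$, both to $0\subset S_1\subset S^u$ and to $S^u\subset S_3\subset\R^4$. By \eqref{eq:super}, $p\ge e(S^u)-k$ and $q\le e(S_3)-e(S^u)$. This proves (i) and (ii).

For (iii) it now suffices to show that $e(S^u)-k\le n$. For dyadic $w$, let $(t',u')$ be an independent copy of $(t,u)$ over $(z,\om_{(x+w,y)})$. By \eqref{eq:copy} and the definition of a $t$-curve, $|u'-u|\ge\delta^{o(w)}$ in the frame. At precision $w-o(w)$, the values of $C$, $D$ and $z(t',u')$ therefore determine $B$. Using \eqref{eq:indep} we obtain $M-k\le(M-e(S^u))+n$, as required.

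\emph{The case $\lambda>0$.} Apply Lemma \ref{lem:step} with $R=(x+h,\gamma(x+h))$, for which $\mu>0$. Integrate over the set of $x$ with $\lambda>0$, and let $h\to0$. By continuity of translations in $L^1_{\rm loc}$ we get $k^-\le k$ and $n\le n^-$. So we may assume that $k^-=k$ and $n^-=n$.

Let $V=\langle1,T\rangle$ and $V'=V\oplus S_1=\langle1\rangle\oplus S^t$. By \eqref{eq:super}, $e(V')-e(V)\ge k$ and $M-e(V')\le p$. Lemma \ref{lem:planar} for $V\subset V'\subset\R^4$, with $\zeta=t$ and $\theta$ empty, gives (i).

Next let $V''=\langle T-t\rangle=V\cap S_3=S^t\cap\langle1,T,U\rangle$. By \eqref{eq:super}, $e(V)-e(V'')\le n$ and $q\le e(V'')$. Lemma \ref{lem:planar} for $0\subset V''\subset V$ gives (ii).

For (iii), note that $F(x+w,y+w)=F(P)+\tau w+o(w)$ for some $\tau$. If $\lambda\ge1$ this holds with $\tau=\sigma$. If $\lambda<1$ it follows from \eqref{eq:trace} with $r=w$ and $r=w/\lambda$. So Lemma \ref{lem:pinned} applies in the frame, over $(z,\om_P)$.

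Let $W=\langle1\rangle\oplus S_1$, and let $W'\subset W$ be the line of polynomials vanishing at $(t',u')$. Its equation is $D+\zeta A=0$. By \eqref{eq:super}, $e(W)\ge n+k$ and $e(W)-e(W')\le n$. Hence $e(W')\ge k$. Lemma \ref{lem:planar} for $0\subset W'\subset W$, with $\theta=(t,u)$, gives (iii).
\end{proof}

\subsection{Routes}
A \emph{jump} is a pair of points $R\ge P$ such that $P$ branches in each variable whose coordinate changes. An \emph{arc} is a compact piece of a $t$-curve or a $u$-curve, parametrized by $\rho=|P|$. Its \emph{flat part} is the set where $dF/d\rho=0$. A \emph{route} $\Gamma$ is a finite decreasing concatenation of jumps and arcs. Its points are the ends of the jumps and the points of the arcs. If $(x_e,y_e)$ is its last point, we put
\[
\cost(\Gamma)=\sum_{\text{jumps}}\big(F(R)-F(P)+\mu/3\big)+10\,|\text{flat parts}|+x_e+F(x_e,y_e).
\]
We will assume that, for some $\eta>0$, the starting point $P_0=(x_0,y_0)$ satisfies
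\begin{equation}\label{eq:A}
F(x,y)\ge\alpha x-\eta\quad\text{for every locked }(x,y)\le P_0.
\end{equation}
This is a consequence of \eqref{eq:frostman}.

\begin{lemma}\label{lem:route}
Assume \eqref{eq:A}. In each of the following cases there is a route from $P_0$ with $\cost(\Gamma)\le(1-\alpha)y_0/3+O(\eta)$.
\begin{enumerate}[(a)]
\item $P_0$ branches in both variables. The route first goes horizontally to $(\varphi(y_0),y_0)$, and its later points have $y<y_0$.
\item $P_0$ branches in $t$, and $\psi(x_0)<y_0$.
\item $P_0$ is locked, and $F(P_0)>0$. The route starts with a jump which decreases both coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
In cases (a) and (b), form a staircase by alternating the moves $(x,y)\mapsto(\varphi(y),y)$ and $(x,y)\mapsto(x,\psi(x))$. Start with the first move in (a) and with the second in (b). All subsequent corners branch in both variables. The horizontal sides are $t$-curves and the vertical sides are $u$-curves. By continuity of $F$, the corners converge to a locked point $P_*=(x_*,y_*)$. Stop at a corner, other than the initial one, within $\eta$ of $P_*$. In case (c) there is no staircase, and $P_*=P_0$.

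If $F(P_*)>0$ we add a \emph{final curve}. It is the part of the completed graph of $\psi$ (if $x_*\le y_*$) or of $\varphi$ (if $x_*>y_*$) where $F<F(P_*)$, down to the last point where $F=0$. It lies strictly below $P_*$ in both coordinates.

On each side, and on the final curve, approximate the set $\{dF/d\rho>0\}$ in measure by finitely many disjoint closed intervals whose upper ends lie in that set. These are the arcs. Cross the remaining intervals by jumps, and jump from the last corner to the first arc of the final curve. The lower ends of these jumps branch as required. We can arrange that the flat parts have total length at most $\eta$, and that $F$ changes by $O(\eta)$ in total on the jumps. By \eqref{eq:A}, the terms of the cost coming from the last point are $O(\eta)$.

On the staircase $\mu=0$. On the arcs of the graph of $\psi$, the change in $x$ is at least the change in $F$, and symmetrically for $\varphi$. Hence
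\[
\sum\mu\le\min\{x_*,y_*\}-F(P_*)+O(\eta)\le(1-\alpha)y_0+O(\eta).\qedhere
\]
\end{proof}

\subsection{Propagation from a marked level}
Fix a route $\Gamma$. For $R\in\Gamma$, let $\wt n[R,\cdot]$ be the essential supremum of the family of functions $n[P,\cdot]$ with $P\in\Gamma$ and $P\le R$. It is the supremum of a countable subfamily. Define
\[
\wt\Psi[R,a]=\Psi[R,a]+\int_a^\infty(\wt n-n)[R,\cdot],\qquad\wt M=M+\wt n-n.
\]
The integral is at most $|R|$, by \eqref{eq:refund}. We have $\wt\Psi\ge\Psi$, with equality at the last point of $\Gamma$, and $\partial_b\wt\Psi=2-\wt M$.

Let $\cM(R)$ be the support of Lebesgue measure restricted to the set of levels $b$ with $k(R,b)>0$ or $\wt n(R,b)<1$. We call its elements \emph{marked}. As $R$ decreases along $\Gamma$, the condition $k>0$ persists for fixed $b$, and the condition $\wt n<1$ persists for fixed $a$.

\begin{lemma}\label{lem:jump}
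Let $R\to P$ be a jump of $\Gamma$. Suppose that $Z=\cM(P)\cap[b,b+m]$ is nonempty, as is the case if $b\in\cM(R)$. Then $\wt\Psi(R,b)\le\wt\Psi(P,b')+\mu/3$ for some $b'\in Z$.
\end{lemma}

\begin{proof}
Since $\wt n[R,\cdot]=\max\{n[R,\cdot],\wt n[P,\cdot]\}$, Lemma \ref{lem:step} gives $\wt\Psi(R,b)\le\wt\Psi(P,b+m)+\int J$. Let $\vartheta_0$ equal $\frac13,\frac12,\frac23$ on the three layers. By \eqref{eq:BL}, the function $J-\vartheta_0(\wt M-2)$ is at most $\frac16,0,\frac16$ on these layers.

Almost everywhere outside $Z$ we have $k=0$ and $\wt n=1$. There $\wt M=e(S_3)+1\in[1,3]$ and $e(S_2)\le\min\{1,\wt M-1\}$. So for any $\vartheta\in[0,1]$, the function $J-\vartheta(\wt M-2)$ is at most $\vartheta-\frac12$, $0$, $\frac12-\vartheta$ on the three layers, outside $Z$.

Let $\vartheta=0$ to the left of $Z$ and $\vartheta=1$ to its right. In between, let $\vartheta(l)=\vartheta_0(\max(Z\cap[b,l]))$. Then $d\vartheta$ is a probability measure on $Z$, and
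\[
\wt\Psi(P,b+m)+\int_b^{b+m}\vartheta\,(\wt M-2)=\int\wt\Psi(P,\cdot)\,d\vartheta .
\]
It remains to bound the integral of $J-\vartheta(\wt M-2)$ by $\mu/3$. Suppose that $Z$ is contained in one outer layer. Then the integrand is at most $\frac12$ on that layer and at most $-\frac12$ on the other one. Otherwise it is at most $\frac16$ on both.
\end{proof}

\begin{lemma}\label{lem:arc}
Let an arc of $\Gamma$ go from $R$ to $P$. Let $b\in\cM(R)$ and $\eta'>0$. Then there is $b'\in\cM(P)$ with $b'+|P|\le b+|R|+\eta'$ and
\[
\wt\Psi(P,b')\ge\wt\Psi(R,b)+F(R)-F(P)-10\,|\text{\rm flat part}|-\eta'.
\]
\end{lemma}

\begin{proof}
By symmetry we may assume that the arc lies on a $t$-curve. Dots denote derivatives in $\rho$. Put $\mu_0=\min\{\dot x,\dot y\}$ and $\mu_1=|\dot x-\dot y|$. Let $S_2=S^t$ where $\dot x\ge\dot y$, and $S_2=S^u$ elsewhere. Use $(a,b)$ as coordinates, so that $\rho=a-b$. We claim that, in the sense of distributions,
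\begin{equation}\label{eq:rates}
\begin{aligned}
\partial_b\wt\Psi&\ge G_b:=\mu_0(2-k-e(S_3))+\mu_1(1-e(S_2)),\\
-\partial_a\wt\Psi&\ge G_a:=G_b+\wt M-2.
\end{aligned}
\end{equation}

To see this, sum \eqref{eq:step} with fixed $a$ over a partition $\rho_0>\dots>\rho_N$ of a subarc. Write $n_j,\wt n_j$ for the functions of $a$ at $\rho_j$. Pointwise,
\[
\max\{n_0,\dots,n_N,\wt n_N\}-n_0\le\wt n_N-n_N+\sum_j(n_{j+1}-n_j)_+.
\]
By \eqref{eq:refund}, the terms $I$ therefore allow us to replace $\Psi$ by $\wt\Psi$. The error tends to zero as the partition exhausts a suitable countable set. Add a fine, randomly translated grid to the partition, and integrate in $a$. The layer terms then converge in mean to the integral of $-G_b$. This proves the first inequality in \eqref{eq:rates}, and shows that $\wt\Psi[\cdot,a]$ drops by at most $10r$ when $\rho$ decreases by $r$. The second inequality follows because $(\partial_a+\partial_b)\wt\Psi=2-\wt M$.

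Off the flat part, $\dot F=\sigma\dot x$. Here $\dot x=\mu_0+\mu_1$ if $S_2=S^t$, and $\dot x=\mu_0$ otherwise. Proposition \ref{prop:local}, together with $e(S^u)\le M/2$, gives almost everywhere
\begin{equation}\label{eq:three}
\begin{aligned}
k>0,\ \wt n=1:&\quad G_a=\mu_0(p+q)+\mu_1(e(S_3)-e(S_2))\ge\dot F,\\
k=0,\ \wt n<1:&\quad G_b=\mu_0(2-p-q)+\mu_1(1-e(S_2))\ge\dot F,\\
k>0,\ \wt n<1:&\quad\tfrac12(G_a+G_b)\ge\mu_0(n-k)+\mu_1(\tfrac M2-e(S_2))\ge\dot F.
\end{aligned}
\end{equation}
In the last line we used $M-2e(S^t)=(p-k)+(n-q)\ge2\sigma$. On the flat part, $G_a,G_b\ge-10$.

It remains to find a path which follows these inequalities and avoids their exceptional sets. Tile the $(a,b)$-plane by squares of side $w$, and keep those inside the strip $|P|<a-b<|R|$. Call a square a $k$-square if $k>0$ on more than half of it, and an $n$-square if $\wt n<1$ on more than half of it. The first property persists when $a$ decreases, and the second when $b$ increases.

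A particle moves from square to square, either by decreasing $a$ through $k$-squares or by increasing $b$ through $n$-squares. It switches direction exactly in the squares which have both properties. Since $b\in\cM(R)$, there is $c>0$ such that for small $w$ we can start $c/w$ particles in distinct squares of the first diagonal, within $\eta'/100$ of the initial point. The motion is reversible, so each square is visited by at most two particles.

By \eqref{eq:rates}, a step increases the mean of $\wt\Psi$ over the current square by at least $w$ times a weighted mean of $G_a$ or $G_b$, in which each of the two squares has weight $\frac12$. So a visited square contributes $w$ times the mean of the relevant expression in \eqref{eq:three}. We may replace this expression by $\dot F$, or by $-10$ on the flat part. The error is $O(w)$ times the sum of the mean oscillations, on that square, of $G_a$, $G_b$, $\mathbf 1_{k>0}$ and $\mathbf 1_{\wt n<1}$.

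The sum of these oscillations over all squares in a bounded region is $o(w^{-2})$. Hence some particle has total error $o(1)$. It visits each diagonal once, never increases $a$, and ends within $O(w)$ of a level in $\cM(P)$. This level is $b'$.
\end{proof}

Applying the two lemmas along $\Gamma$, and \eqref{eq:base} at its end, we obtain:

\begin{corollary}\label{cor:marked}
Let $R\in\Gamma$ and $a=b+|R|$. Suppose that $b\in\cM(R)$, or that $\Gamma$ has a jump $R\to P$ such that $[b,b+m]$ meets $\cM(P)$. Then
\[
\wt\Psi(R,b)\le-F(R)+\cost(\Gamma)+2(a-1)_+.
\]
\end{corollary}

\subsection{A second line, and resampling}
We next show that one line meeting $z$ at height $t$, in the plane selected by $u$, can replace a mark.

\begin{lemma}\label{lem:witness}
Let $P_0$ branch in both variables and satisfy \eqref{eq:A}, and let $b+|P_0|\le1$. Assume the following.
\begin{enumerate}[(i)]
\item There is a line $z'$ such that the profile $F'$ of $(z',t,u)$ agrees with $F$ at all points $\le P_0$. In the frame of $Q(P_0,b)$, the difference $z-z'$ is a unit multiple of $(T-t)(U-u)$, modulo $\cO_{r_0}$ for some $r_0>0$.
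\item $\int_b^{b+r}k(R,\cdot)>0$ for all $r>0$ and all $R=(x,y)\le P_0$ with $y<y_0$.
\end{enumerate}
Then $\Psi(P_0,b)\le-F(P_0)+(1-\alpha)y_0/3+O(\eta)$.
\end{lemma}

\begin{proof}
Take the route of Lemma \ref{lem:route}(a), and then a small $\eta'>0$. Consider the points $R\in\Gamma$ such that $\cM(R)$ meets $[b,b+\eta']$, or $R$ starts a jump as in Corollary \ref{cor:marked}, or $R$ is the last point. Let $R_*$ be their supremum. By (ii), $R_*$ lies on the first horizontal side. Corollary \ref{cor:marked}, with \eqref{eq:base} and \eqref{eq:rates}, gives
\[
\wt\Psi(R_*,b)\le-F(R_*)+\cost(\Gamma)+O(\eta').
\]
We now travel from $P_0$ to $R_*$ with $b$ fixed.

Choose points $P_0=R_0>R_1>\cdots$ along the whole of $\Gamma$. Include $R_*$ and the ends of all jumps and arcs, and let the mesh on arcs be $w<\min\{r_0,\eta'\}$. Put $N_j[\cdot]=\max_{i\ge j}n[R_i,\cdot]$. Define $\Psi_j$ like $\wt\Psi(R_j,b)$, with $N_j$ in place of $\wt n$. Thus $\Psi(R_j,b)\le\Psi_j\le\wt\Psi(R_j,b)$. For a step before $R_*$, of length $m_j$, Lemma \ref{lem:step} gives
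\begin{equation}\label{eq:fat}
\Psi_{j+1}-\Psi_j\ge\int_b^{b+m_j}\big(p-(1-N_{j+1})\big),
\end{equation}
with the integrand evaluated at $R_{j+1}$. Except possibly for one step of length at most $w$, the levels in this integral are unmarked. So $k=0$ and $\wt n=1$ there.

We claim that the terms $1-N_{j+1}$ contribute $O(\eta')$ per arc, once enough points are included. For a jump, $N_{j+1}$ increases to $\wt n=1$. On an arc, fix a finite $\eta'/2$-net. Apart from a final portion of length $O(\eta')$, each value of $a$ occurring in \eqref{eq:fat} is unmarked at a later point of the net. At each net point $N$ increases to $\wt n$. This proves the claim.

Since $k=0$, \eqref{eq:super} gives $p\ge e(S^u)$. On an arc, work in the frame of $Q(R_{j+1},b)$. By (i), the tuple $(z',\om_{R_{j+1}},[u]_{m_j})$ determines the cell, and also $z$ modulo $S^u$ at precision $m_j$. Given this tuple, $[z]_{m_j}$ determines $[t]_{m_j}$. Hence, writing $R_j=(x_j,y_0)$,
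\[
\int_b^{b+m_j}p\ge E_{m_j}(S^u;b)\ge F'(x_j,y_0+w)-F'(x_{j+1},y_0+w).
\]
Along each arc this sums to the change in $F$, up to $O(w)$. On jumps we use $p\ge0$. Letting $w\to0$ and then $\eta'\to0$ proves the lemma.
\end{proof}

The correction in $\wt\Psi$ depends on the route. To transfer it to another route, we realize it by changing the line.

\begin{lemma}\label{lem:resample}
Assume \eqref{eq:frostman}. Let $P=(x,y)\le P'=(x,y')$, with $x\le1$. Let $\hat u$ satisfy $[\hat u]_y=[u]_y$, and let $\Gamma$ be a route from $P$ for $(z,t,\hat u)$, as built in Lemma \ref{lem:route}(a). Let $W=Q[P,a]$. Then there is $z^*\equiv z$, with profile $F^*$ relative to $(t,u)$, such that:
\begin{enumerate}[(i)]
\item $z^*-z$ has coefficients in $\cO_0$ in the frame of $W$;
\item $H(z^*|W,\om_{P'})\ge H(z|W)+(\wt\Psi-\Psi)[P,a]-\eta$;
\item the increments of $F^*$ between points $P\le R\le R'$ are at least those of $F$;
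\item $F^*$ satisfies \eqref{eq:A} at $P'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose points $P=P_0>\dots>P_N$ of $\Gamma$, with $P_j=(x_j,y_j)$, including the ends of all jumps and arcs. Put $I_j=I(z;\om_{P_j}|Q[P_{j+1},a])$. By \eqref{eq:refund}, we can arrange that $\sum I_j\ge(\wt\Psi-\Psi)[P,a]-\eta$. Let $z_0=z$. Given $z_j$, let $W_j$ be its cell $Q[P_j,a]$, and let $z_{j+1}$ be an independent copy of $z_j$ over $W_j$. Put $z^*=z_{N+1}$. Then (i) is clear.

Replacing $z_j$ by $z_{j+1}$ preserves the profile at points $\le P_j$. For $P_j\le R\le R'$, it changes the increment from $R$ to $R'$ into $H(\om_{R'}|\om_R,W_j)$, which is at least its old value. So no increment decreases between two points that are comparable with all the $P_j$. This proves (iii). Moreover,
\[
F^*(P_j)-F^*(P_{j+1})\ge H(\om_{P_j}|W_{j+1})=F(P_j)-F(P_{j+1})+I_j,
\]
and $F^*(P')-F^*(P)\ge H(\om_{P'}|W)$. Since $H(z^*|W,\om_{P'})=H(z)+F^*(P')-H(W,\om_{P'})$, we get (ii).

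Let $S=(\xi,\upsilon)\le P'$ be locked for $F^*$. If $\xi\le x_N$, then $F^*(S)\ge F^*(\xi,0)=f(\xi)$. If $x_{j+1}\le\xi\le x_j$ and $y_{j+1}\le\upsilon$ for some $j$, then $F^*(S)\ge F^*(\xi,y_{j+1})\ge f(\xi)$.

Otherwise, let $i$ be the last index with $y_i>\upsilon$. Then $\xi>x_i$, and $F^*(S)\ge f(x_i)$ in the same way. Since $S$ is locked and increments have not decreased, $F(\cdot,y_j)$ is constant on $[x_j,\min\{x_{j-1},\xi\}]$ for $1\le j\le i$. In particular, $P_j$ does not branch in $t$ when this interval is nontrivial.

All points on the vertical sides of the staircase, and the first point of $\Gamma$ on the final curve, do branch in $t$. It follows that the nontrivial intervals, which cover $[x_i,\xi]$, all start on arcs of the final curve. If this curve is the graph of $\psi$, then $f(\xi)=f(x_i)$. If it is the graph of $\varphi$, the intervals correspond to horizontal pieces of the flat parts, so $\xi\le x_i+\eta$. In both cases $F^*(S)\ge\alpha\xi-\eta$.
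\end{proof}

\subsection{Conclusion of the proof}\label{sec:end}
We return to the pair $(z,t)$ satisfying \eqref{eq:frostman}. Fix $0<\e<1-\alpha$.

A \emph{state} consists of numbers $x,y\ge0$ and $b$, with $x+y\le1$ and $a\le1$, together with an element $u\in\cO_0$ modulo $\cO_y$ and an ordering of the two horizontal coordinates of $\R^3$. When $y=0$ the last two choices do not affect $\Psi$, and we identify them. The cosets $u+\cO_y$ then form a tree, with $y$ the distance to the root. It is complete, by saturation. We measure the distance between states by the tree distance plus the differences in $x$ and in $b$. The function
\[
\cP=\Psi+\frac{f(x)+\alpha x}{2}-\frac{1-\alpha}{2}\,y-\e x
\]
is Lipschitz and bounded above.

\begin{prop}\label{prop:final}
$\cP\le0$ at every state.
\end{prop}

This implies \eqref{eq:goal}, and hence Theorem \ref{thm:disc}. Indeed, $Q=Q((1,0),0)$ and $[(g+tv,t)]_1$ determine each other, and
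\[
H(Q)=f(1)+1-\beta-\Psi((1,0),0)\ge1-\beta+\tfrac12(3f(1)+\alpha)-\e\ge1+2\alpha-\beta-\e .
\]

\begin{proof}[Proof of Proposition \ref{prop:final}]
Suppose not. By Ekeland's variational principle \cite{Ek}, there is a state with $\cP>0$ such that moving a distance $d$ increases $\cP$ by at most $\e d/4$. We refer to this as maximality. Fix this state, and let $Q$ be its cell and $\Psi_0$ its value of $\Psi$. By \eqref{eq:base}, $x>0$. We will show that, for every $\eta>0$,
\begin{equation}\label{eq:want}
\Psi_0\le-f(x)+(1-\alpha)y/3+O(\eta).
\end{equation}
By \eqref{eq:frostman} this gives $\cP\le0$, a contradiction.

\emph{Step 1: two consequences of maximality.} First, $F(x,y)=f(x)$. Otherwise $r=y-\psi(x)>0$, and $R=(x,\psi(x))$ branches in $u$. By \eqref{eq:step} and \eqref{eq:BL}, $\Psi_0\le\frac12(\Psi(R,b)+\Psi(R,b+r))$. One of these two states increases $\cP$ by at least $(1-\alpha)r/2$, at distance at most $2r$. This contradicts maximality.

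Second, we may assume that
\begin{equation}\label{eq:branch}
H([v_1]_{b+r}|Q)>0\quad\text{for all }r>0.
\end{equation}
If $y>0$ and this fails for a small $r$, then $\Psi((x,y-r),b+r)\ge\Psi_0$, because refining $B$ costs at most $r$. If $y=0$ and $H([v]_{b+r}|Q)=0$, then $\Psi((x-r,0),b+r)\ge\Psi_0+r$. Both contradict maximality. So when $y=0$, \eqref{eq:branch} holds for one of the two orderings of the coordinates.

\emph{Step 2: the cases with an immediate mark.} By \eqref{eq:branch} and \eqref{eq:kernel}, the level $b$ is marked at every route point which is strictly below $(x,y)$ in both coordinates. If $(x,y)$ is locked, \eqref{eq:want} follows from Lemma \ref{lem:route}(c) and Corollary \ref{cor:marked}.

Otherwise $F(x,y)>F(0,y)$. Then there is $x'<x$ such that $P=(x',y)$ branches in $t$ and $F(P)\ge f(x)-\eta$. Suppose that $\psi(x')<y$. Take $y'\in(\psi(x'),y)$ within $\eta$ of $y$. Jump from $(x,y')$ to $(x',y')$, and continue by Lemma \ref{lem:route}(b). Corollary \ref{cor:marked} again gives \eqref{eq:want}.

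So we may assume that $F(P)=f(x')$. Put $m=x-x'$.

\emph{Step 3: extending the plane.} Consider $0\le l\le m$ and changes of $u$ within $u+\cO_y$. Call such a choice \emph{admissible} if, with $P'=(x',y+l)$,
\[
F(P')=f(x')\quad\text{and}\quad Q':=Q(P',b)\text{ is determined by }Q.
\]
The choice $l=0$ is admissible, and admissibility passes to limits of nested cosets. Fix an admissible choice which cannot be extended. The point $P'$ branches in $t$. In the frame of $Q'$, write $\partial_Uz=X_1+TX_2$. Then $A=X_2$ and $B=X_1+tX_2$.

We claim that $l<m$. If $l=m$, then $Q$ and $(Q',[t]_m,[B]_m)$ determine each other. Apply Corollary \ref{cor:tools}(b) over $Q'$, and add $H(z|Q',[X]_m)$ to both sides. For some $h\in[0,m]$ we get
\[
H(z|Q)\le H(z|Q',[X]_h)+h-\tfrac12(m+f(x)-f(x')).
\]
The pair $(Q',[X]_h)$ determines $Q((x',y+m-h),b+h)$. At this state, $\Psi$ is therefore at least $\Psi_0+\frac12(m+f(x)-f(x'))$. So $\cP$ has increased by at least $\e m$, at distance $2m$. This contradicts maximality and proves the claim.

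Let $z'$ be an independent copy of $z$ over $(Q,Q')$. By \eqref{eq:branch} and \eqref{eq:copy}, the coefficient $A$ of $z-z'$ is a unit in the frame of $Q'$. Replace $u$ by the zero of $\partial_T(z-z')$. This does not change $u+\cO_{y+l}$. In the frame of $Q'$ we now have
\begin{equation}\label{eq:partner}
z-z'=(\text{unit})\cdot(T-t)(U-u)\pmod{\cO_{m-l}}.
\end{equation}

We claim that $P'$ branches in $u$. Otherwise, for some $0<r\le m-l$, the pair $\Lambda=([u]_r,[C]_r)$ in this frame is determined by $(z,Q)$. Hence it is independent of $z'$ over $Q$. Let $\Lambda_1$ be an independent copy of $\Lambda$ over $(Q,Q',z')$. Then $(\Lambda,\Lambda_1)$ is also independent of $z'$ over $Q$.

Both $\Lambda$ and $\Lambda_1$ describe points on the graph of the affine function $\partial_Tz'$. If $H(\Lambda|Q)>0$, their abscissae are not congruent modulo $\cO_r$. They then determine the slope of that function to some positive precision, contrary to \eqref{eq:branch}. So $Q$ determines $\Lambda$. But then $l+r$ is admissible, contrary to our choice.

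\emph{Step 4: paying for the extension.} Let $\chi=H([v_1]_{b+l}|Q)$. Since $Q$ determines $Q'$, we have $\chi=H([v]_{b+l}|Q)$. Therefore
\begin{equation}\label{eq:thin}
\Psi((x-l,y),b+l)\ge\Psi_0+l-\chi.
\end{equation}
As $f(x)-f(x-l)\le\eta$, maximality gives
\begin{equation}\label{eq:chi}
\chi\ge l/2-\eta.
\end{equation}

We also have
\begin{equation}\label{eq:bush}
H([X]_l|Q')\ge2\chi.
\end{equation}
Indeed, let $Y=([t]_l,[B]_l)$, and let $Y_1$ be an independent copy over $(Q',[X]_l)$. Since $P'$ branches in $t$, the pair $(Y,Y_1)$ determines $[X]_l$. Hence $H([X]_l|Q')\le2I([X]_l;Y|Q')$. This gives \eqref{eq:bush}, because $Q$ determines $(Q',Y)$ and so $H([X]_l|Q',Y)\ge\chi$.

\emph{Step 5: the last dichotomy.} Choose $\hat u$ generically in $[u]_y\cap\delta^2\Z$. For the configuration $(z,t,\hat u)$, the point $P$ branches in both variables. Take the route $\Gamma$ from $P$ given by Lemma \ref{lem:route}(a). If $[b,b+m]$ meets $\cM(P)$, we add the jump $(x,y)\to P$ at the start of $\Gamma$, and Corollary \ref{cor:marked} gives \eqref{eq:want}.

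Otherwise $\wt n=1$ almost everywhere on $[b,b+m]$, so $e(S^t)-1\le\wt M-2$ there. By \eqref{eq:step}, $\Psi((x-l,y),b+l)\le\wt\Psi(P,b+l)$. Together with \eqref{eq:thin}, this gives
\begin{equation}\label{eq:almost}
\Psi_0\le\wt\Psi(P,b+l)+\chi-l.
\end{equation}

Fix $0<r_0\le\min\{\eta,m-l\}$, and apply Lemma \ref{lem:resample} with $W=Q(P,b+l+r_0)$. Let $\Psi^*$ refer to the configuration $(z^*,t,u)$. In the frame of $Q'$ we have $z^*=z$ modulo $\cO_{r_0}$. The pairs $(W,Q')$ and $(W,\om_{P'})$ determine each other, and they determine $[X]_l$. By \eqref{eq:bush},
\[
H(z^*|Q')=H(W|Q')+H(z^*|W,\om_{P'})\ge2\chi+H(z^*|W,\om_{P'}).
\]
Lemma \ref{lem:resample}(ii) and \eqref{eq:almost} now give
\begin{equation}\label{eq:star}
\Psi^*(P',b)\ge\wt\Psi(P,b+l)+2\chi-l-O(\eta)\ge\Psi_0+\chi-O(\eta).
\end{equation}

We check that Lemma \ref{lem:witness} applies to $(z^*,t,u)$ at $P'$. The branching and \eqref{eq:A} follow from Lemma \ref{lem:resample}(iii) and (iv). For hypothesis (i), choose $z'^*$ with $(z',z'^*)\equiv_{Q'}(z,z^*)$, and use \eqref{eq:partner}.

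For hypothesis (ii), let $R\le P'$ have ordinate smaller than $y+l$. For small $r$, the quantity $E_r(S_1;b)$ at $R$ is the same for $z^*$ as for $z$. The data on which it is conditioned are determined by $(Q,Q')$, and hence by $Q$. So it is positive, by \eqref{eq:branch}.

Lemma \ref{lem:witness}, with \eqref{eq:star} and \eqref{eq:chi}, yields
\[
\Psi_0\le-f(x')+\frac{(1-\alpha)(y+l)}3-\frac l2+O(\eta).
\]
Since $f(x')\ge f(x)-\eta$, this implies \eqref{eq:want} and completes the proof.
\end{proof}

\appendix
\section{\texorpdfstring{The bound $1+2\alpha$ is attained}{The bound is attained}}

We use Wolff's construction \cite{Wolff} in each horizontal coordinate. We may assume that $\alpha<1$. Let $r_0=1$. Choose very rapidly increasing integers $k_j,m_j$ such that $r_j=10/(r_{j-1}k_jm_j^2)$ satisfies $k_j=r_j^{-\alpha+o(1)}$ and $r_{j-1}=r_j^{o(1)}$. The set
\[
Y=\{t\in[0,1]:\operatorname{dist}(t,k_j^{-1}\Z)\le r_j\text{ for all }j\}
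\]
has Hausdorff dimension $\alpha$; see \cite[Chapter 4]{Fal}.

By nested intervals, choose $\theta\in[2,3]$ such that, for every $j$, the number $\theta k_j$ is within $m_j^{-2}$ of $1/(r_{j-1}m_j)$ modulo $1$. Let $v$ range over the points of $m_j^{-1}\Z$ in any interval of length $2r_{j-1}$. Then the numbers $\theta v$ are $r_j$-dense modulo $(k_jm_j)^{-1}\Z$. By successive approximation, for each $\zeta\in[0,1]^2$ there is a bounded $v\in\R^2$ with the following property: for all $j$, the vectors $v$ and $g=\zeta-\theta v$ are within $O(r_j)$ of $m_j^{-1}\Z^2$ and $(k_jm_j)^{-1}\Z^2$, respectively.

The set of all resulting points $(g+tv,t)$, $t\in Y$, is covered by $O(k_j^3m_j^2)=r_j^{-1-2\alpha+o(1)}$ balls of radius $r_j$. The projective map $(X,t)\mapsto(X,1)/(\theta-t)$ is bi-Lipschitz on this set, and sends the line $(v,g)$ to a line with direction $(\zeta,1)$. A finite union of rotated copies of the image is an $\alpha$-Furstenberg set of Hausdorff dimension at most $1+2\alpha$.

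\end{document}
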